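\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\title{Unconditional structure of Sobolev spaces on planar domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a bounded planar domain $\Omega$ whose Sobolev space $W^{1,p}(\Omega)$ has no unconditional basis for any $1<p<\infty$, $p\neq2$. The space even fails local unconditional structure, so it is isomorphic neither to $L^p$ nor to any other Banach lattice. The domain has infinitely many holes, and this cannot be avoided: on a bounded finitely connected planar domain, $W^{1,p}$ is isomorphic to $L^p$ however rough the boundary is.
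\end{abstract}

\section{Introduction}

The search for bases in Sobolev spaces, and for their isomorphic type, is an old one. For $1<p<\infty$, Bessel potentials identify $W^{1,p}(\R^n)$ with $L^p$, and the Haar system then supplies an unconditional basis. On a domain, the known constructions call for some regularity of the boundary. Schauder bases on regular domains were obtained by Fu\v{c}\'{\i}k, John and Ne\v{c}as \cite{FJN}. Ciesielski and Figiel \cite{CF} built unconditional spline bases on smooth compact manifolds with boundary, and wavelet bases on domains are the subject of Triebel's book \cite{Tri}. Pe{\l}czy\'nski and Wojciechowski \cite{PW2} proved that $W^{1,p}(\Omega)$ is isomorphic to $W^{1,p}(\R^n)$ whenever there is a bounded linear extension operator. By a theorem of Jones \cite{Jon}, this covers all quasidiscs.

The endpoint $p=1$ behaves differently, see Kislyakov \cite{Kis}. In two or more variables, $W^{1,1}$ is not isomorphic to a Banach lattice \cite{PW1}. That obstruction is already present on a square, and it disappears for $p>1$.

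Much less is known without an extension operator. The classification in \cite{PW2} leaves open whether, for $1<p<\infty$ and an arbitrary domain, $W^{1,p}(\Omega)$ is isomorphic to $L^p$, or at least has an unconditional basis. The closest result we know for rough planar domains is due to Roginskaya and Wojciechowski \cite{RW}, who established the bounded approximation property of $W^{1,1}(\Omega)$ for bounded simply connected $\Omega$. Here we answer both questions in the plane. The answer is negative for every $p\neq2$, and it is positive for bounded domains with finitely many holes.

Thin corridors allow a domain to imitate any weighted planar graph, so it is instructive to recall a related discrete problem. Fefferman and Klartag \cite{FK} studied linear Sobolev extension from the leaves of a weighted tree, which amounts to complementing certain subspaces of $\ell_p^n$. Bounds independent of the tree were recently found by Yang, Yuan and Zhao \cite{YYZ} and by Jiang and Luli \cite{JL}. The latter rescale the tree by a $p$-harmonic function and construct an extension whose slopes form a martingale.

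We use the same kind of rescaling on graphs with many cycles, where it leads to a negative result. Our graphs arise by repeated substitution of edges, as in Lee and Raghavendra \cite{LR}. For the link between such graphs and the Haar system, see Dilworth, Kutzarova and Ostrovskii \cite{DKO}. The point is to keep some edges that carry no current. They add an $\ell_p$ term to the martingale norm, and a vector valued relative of Rosenthal's space $X_p$ \cite{Ros} appears. We then rule out unconditional structure by testing on two dimensional subspaces. This method is due to Johnson, Lindenstrauss and Schechtman \cite{JLS}, and was developed by Ketonen \cite{Ket}, Borzyszkowski \cite{Bor}, and Komorowski and Tomczak-Jaegermann \cite{KTJ}.

\section{Definitions and main results}

Scalars are real, $1<p<\infty$, and $q$ is the conjugate exponent. We write $C_p$ for constants that depend only on $p$. A domain is a nonempty connected open set $\Omega\subset\R^2$. It is finitely connected if its complement has finitely many components. The space $W^{1,p}(\Omega)$ carries the norm $(\|f\|_p^p+\|\nabla f\|_p^p)^{1/p}$.

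Following Gordon and Lewis \cite{GL}, a Banach space $X$ has \emph{local unconditional structure} with constant $D$ if the inclusion of every finite dimensional subspace into $X$ factors through a finite dimensional space with a $1$-unconditional basis, the product of the two operator norms being at most $D$. Spaces with an unconditional basis, Banach lattices, and their complemented subspaces have this property, see \cite{FJT}. We prove two theorems.

\begin{theorem}\label{T:main}
There is a bounded domain $\Omega\subset\R^2$ such that $W^{1,p}(\Omega)$ fails local unconditional structure for every $p\in(1,\infty)\setminus\{2\}$. In particular, it has no unconditional basis and is not isomorphic to a complemented subspace of $L^p$ or of any other Banach lattice.
\end{theorem}

\begin{theorem}\label{T:finite}
If $\Omega\subset\R^2$ is a bounded finitely connected domain and $1<p<\infty$, then $W^{1,p}(\Omega)$ is isomorphic to $L^p(0,1)$.
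\end{theorem}

Both will be derived from more precise statements, for which we need some notation. We write $X\prec_C Y$ if there are linear maps $A:X\to Y$ and $B:Y\to X$ with $BA=I$ and $\|A\|\|B\|\leq C$.

A \emph{resolution} of a finite dimensional space $Z$ is a finite family of pairs $(z_j,z_j^*)\in Z\times Z^*$ such that $z=\sum_j z_j^*(z)z_j$ for all $z$. Its \emph{form} is
\[
\beta(z,z^*)=\sum_j|z_j^*(z)|\,|z^*(z_j)|.
\]
Let $\chi(Z)$ be the infimum of those $D$ for which some resolution satisfies $\beta(z,z^*)\leq D\|z\|\|z^*\|$ for all $z,z^*$. A $1$-unconditional basis gives $\chi=1$. Transporting resolutions by $A$ and $B$, we see that $Z\prec_C Y$ implies $\chi(Z)\leq C\chi(Y)$. Consequently, if $X$ has local unconditional structure with constant $D$, then
\begin{equation}\label{e:lust}
Z\prec_C X\quad\Longrightarrow\quad\chi(Z)\leq CD.
\end{equation}

A \emph{network} $G$ is a finite connected simple graph with oriented edges and weights $w_e>0$. For a function $u$ on the vertices, $du(e)$ is its increment along $e$. Let $\dot W^{1,p}(G)$ be the space of functions modulo constants, with $\|u\|^p=\sum_e w_e|du(e)|^p$.

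\begin{theorem}\label{T:graphs}
For $p\neq2$, the numbers $\chi(\dot W^{1,p}(G))$ are unbounded as $G$ ranges over planar networks.
\end{theorem}

\begin{theorem}\label{T:proj}
Let $\Omega\subset\R^2$ be a bounded finitely connected domain. Then $\{(f,\nabla f):f\in W^{1,p}(\Omega)\}$ is complemented in $L^p(\Omega;\R^3)$.
\end{theorem}

\section{The counterexample}

Throughout this section $p\neq2$, and we put
\[
\theta=\tfrac12-\tfrac1p,\qquad\rho=\min\{p,2\}.
\]
We start from a graph with two seminorms, one on vertical and one on horizontal edges. Iterating it gives networks whose unconditional structure has to respect both seminorms. We then choose the graph so that this is impossible.

\subsection{Martingale representation}

A \emph{cell} is a finite connected simple oriented graph $\Gamma$ with the following data.
\begin{enumerate}
\item Two nonadjacent vertices $s,t$ such that $\Gamma$ with an additional edge $st$ is planar.
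\item A height function $h$ with $h(s)=0$, $h(t)=1$ and $b_e:=dh(e)\geq0$ on all edges. The edges with $b_e>0$ are called \emph{vertical} and form the set $\mathcal V$. The others are \emph{horizontal} and form the set $\mathcal H$.
\item Currents $a_e>0$, $e\in\mathcal V$, that make up a unit flow from $s$ to $t$. That is, $\sum_{e\in\mathcal V}a_e\,du(e)=u(t)-u(s)$ for every $u$.
\item Weights $\lambda_e>0$, $e\in\mathcal H$.
\end{enumerate}
Taking $u=h$, we see that $\mu_e=a_eb_e$ is a probability on $\mathcal V$. Let $F$ be the space of functions on the vertices that vanish at $s$ and $t$. For $u\in F$, the slope $\xi u(e)=du(e)/b_e$ is a random variable on $(\mathcal V,\mu)$ with mean zero. Define the seminorms
\[
|u|_V=\|\xi u\|_{L^\rho(\mu)},\qquad |u|_H=\Big(\sum_{e\in\mathcal H}\lambda_e|du(e)|^p\Big)^{1/p}.
\]
For $\ell\in F^*$, let $|\ell|_V^*=\sup\{\ell(u):|u|_V\leq1\}$, and likewise $|\ell|_H^*$. These may be infinite.

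Let $e_1,e_2,\dots$ be independent random edges with law $\mu$. We denote by $Z_N$ the space $F^N$ with the norm
\begin{equation}\label{e:Z}
\|(u_k)\|^p=\E\Big|\sum_{k=1}^N\xi u_k(e_k)\Big|^p+K^p\sum_{k=1}^N|u_k|_H^p,\qquad K=N^{\theta/2}.
\end{equation}
We rely on three classical inequalities for finite sequences $(X_k)$ of random variables.

\begin{theorem}[Burkholder \cite{Bur}, Stein \cite{Ste}, Rosenthal \cite{Ros}]\label{T:classical}\leavevmode
\begin{enumerate}
\item[(i)] If the $X_k$ are martingale differences, then $\|\sum X_k\|_p$ and $\|(\sum X_k^2)^{1/2}\|_p$ agree up to a factor $C_p$.
\item[(ii)] If $(\mathcal F_k)$ is a monotone sequence of $\sigma$-algebras, then
\[
\Big\|\Big(\sum\E[X_k\mid\mathcal F_k]^2\Big)^{1/2}\Big\|_p\leq C_p\Big\|\Big(\sum X_k^2\Big)^{1/2}\Big\|_p.
\]
\item[(iii)] If $p>2$ and the $X_k$ are independent with mean zero, then
\[
\Big\|\sum X_k\Big\|_p\leq C_p\Big(\sum\|X_k\|_2^2\Big)^{1/2}+C_p\Big(\sum\|X_k\|_p^p\Big)^{1/p}.
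\]
\end{enumerate}
\end{theorem}

\begin{lemma}\label{L:rep}
For every cell and every $N$ there is a planar network $G_N$ with $Z_N\prec_{C_p}\dot W^{1,p}(G_N)$.
\end{lemma}

\begin{proof}
Let $G_0$ be a single vertical edge. To pass from $G_k$ to $G_{k+1}$, replace every vertical edge by a copy of $\Gamma$, with $s$ at its tail and $t$ at its head. Horizontal edges are never replaced. These graphs are connected, simple and planar.

The vertical edges of $G_k$ are indexed by the words $I\in\mathcal V^k$. The horizontal edges of $G_N$ are indexed by the pairs $(I,e)$ with $|I|<N$ and $e\in\mathcal H$. Let $b_I$ and $\mu_I$ be the products of $b_e$ and of $\mu_e$ over the letters of $I$. We give $G_N$ the weights
\[
w_I=\mu_Ib_I^{-p}\quad(|I|=N),\qquad w_{(I,e)}=K^p\lambda_e\mu_Ib_I^{-p}.
\]

Let $U$ be a function on $G_N$. The ends of every $I$ with $|I|\leq N$ are vertices of $G_N$, so we may set $M(I)=dU(I)/b_I$. On the copy of $\Gamma$ that replaced $I$, we can write uniquely
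\[
U=\text{const}+b_I\big(M(I)h+u_I\big),\qquad u_I\in F.
\]
Conversely, any choice of $M(\emptyset)$ and of $(u_I)_{|I|<N}$ determines $U$ recursively, up to a constant. Taking increments gives
\[
M(Ie)=M(I)+\xi u_I(e)\quad(e\in\mathcal V),\qquad dU(I,e)=b_I\,du_I(e)\quad(e\in\mathcal H).
\]
Hence $M_k=M(e_1\cdots e_k)$ is a martingale, and
\begin{equation}\label{e:rep}
\|U\|^p=\E|M_N|^p+K^p\sum_{|I|<N}\mu_I|u_I|_H^p.
\end{equation}

Define $A:Z_N\to\dot W^{1,p}(G_N)$ by $M(\emptyset)=0$ and $u_I=u_{|I|+1}$. By \eqref{e:rep} it is an isometry. Define $BU=(\bar u_k)$, where $\bar u_k=\sum_{|I|=k-1}\mu_Iu_I$. Then $BA=I$, and by convexity
\[
\sum_k|\bar u_k|_H^p\leq\sum_{|I|<N}\mu_I|u_I|_H^p.
\]
For the other term of \eqref{e:Z} we follow Bourgain \cite{Bou}. The variables
\[
\xi\bar u_k(e_k)=\E[M_k-M_{k-1}\mid e_k,\dots,e_N]
\]
are independent with mean zero. Parts (i), (ii) and again (i) of Theorem \ref{T:classical} give
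\[
\Big\|\sum_k\xi\bar u_k(e_k)\Big\|_p\leq C_p\|M_N-M_0\|_p\leq2C_p\|M_N\|_p.
\]
So $\|B\|$ is bounded in terms of $p$ alone.
\end{proof}

\subsection{Bilinear estimates}

Let $\eps_i,\eps_i'$ be independent random signs. The form of any resolution satisfies
\begin{equation}\label{e:random}
\sum_i\beta(x_i,\ell_i)\leq3\,\E\,\beta\Big(\sum_i\eps_ix_i,\sum_i\eps_i'\ell_i\Big).
\end{equation}
Indeed, for each $j$, apply Cauchy--Schwarz to $\sum_i|z_j^*(x_i)||\ell_i(z_j)|$. Then use Khintchine's inequality $(\sum c_i^2)^{1/2}\leq\sqrt3\,\E|\sum\eps_ic_i|$ on both factors.

\begin{lemma}\label{L:two}
Fix a cell and suppose that $\chi(Z_N)<D$ for all $N$. Then there are resolutions of $F$ whose forms $\beta_N$ satisfy
\begin{align}
\limsup_{N\to\infty}\beta_N(x,\ell)&\leq C_pD\,|x|_H|\ell|_H^*,\label{e:H}\\
\limsup_{N\to\infty}\beta_N(x,\ell)&\leq C_pD\,|x|_V|\ell|_V^*,\label{e:V}
\end{align}
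for all $x\in F$ and all $\ell\in F^*$ for which the dual norm in question is finite.
\end{lemma}

\begin{proof}
Take a resolution $(z_j,z_j^*)$ of $Z_N$ whose form $\beta$ is bounded by $D$. Let $\iota_k:F\to Z_N$ and $\pi_k:Z_N\to F$ be the coordinate maps. The pairs $(N^{-1}\pi_kz_j,\,z_j^*\iota_k)$, over all $j$ and $k$, are a resolution of $F$ with form
\[
\beta_N(x,\ell)=\frac1N\sum_{k=1}^N\beta(\iota_kx,\ell\pi_k).
\]
We can estimate this sum term by term, or by \eqref{e:random}. Since \eqref{e:Z} is invariant under permutations of the coordinates, we get
\begin{align}
\beta_N(x,\ell)&\leq D\,\|\iota_1x\|\,\|\ell\pi_1\|,\label{e:one}\\
\beta_N(x,\ell)&\leq\frac{3D}{N}\max_\pm\Big\|\sum_k\pm\iota_kx\Big\|\,\max_\pm\Big\|\sum_k\pm\ell\pi_k\Big\|.\label{e:all}
\end{align}

Let $p>2$, so that $K\to\infty$. We have
\[
\|\iota_1x\|\leq\|\xi x\|_p+K|x|_H,\qquad\|\ell\pi_1\|\leq K^{-1}|\ell|_H^*,
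\]
and \eqref{e:one} gives \eqref{e:H}. Next, $KN^{1/p}=N^{1/2-\theta/2}$, so Rosenthal's inequality yields
\[
\Big\|\sum_k\pm\iota_kx\Big\|\leq N^{1/2}\big(C_p|x|_V+o(1)\big).
\]
By orthogonality, $\sum_k|u_k|_V^2=\|\sum_k\xi u_k(e_k)\|_2^2\leq\|(u_k)\|^2$. Therefore $\|\sum_k\pm\ell\pi_k\|\leq N^{1/2}|\ell|_V^*$, and \eqref{e:all} gives \eqref{e:V}.

Let $p<2$, so that $K\to0$. The two estimates now change roles. Conditioning on $e_1$ shows that $|u_1|_V\leq\|(u_k)\|$. Thus
\[
\|\iota_1x\|\leq|x|_V+K|x|_H,\qquad\|\ell\pi_1\|\leq|\ell|_V^*,
\]
and \eqref{e:one} gives \eqref{e:V}. Finally,
\[
\Big\|\sum_k\pm\iota_kx\Big\|\leq N^{1/2}\|\xi x\|_2+KN^{1/p}|x|_H=KN^{1/p}\big(|x|_H+o(1)\big),
\]
while $\|\sum_k\pm\ell\pi_k\|\leq K^{-1}N^{1/q}|\ell|_H^*$ by H\"older's inequality. So \eqref{e:all} gives \eqref{e:H}.
\end{proof}

\subsection{The cell: horizontal and vertical estimates}

Fix an integer $r\geq2$ and put $m=3^r$ and $\Lambda=r^{\theta/2}$. Choose $0<\eta\leq\frac14$ with
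\begin{equation}\label{e:eta}
\eta^{1-1/\rho}\leq r^{-|\theta|/2}.
\end{equation}
A last parameter $0<\kappa<1$ will be chosen in Lemma \ref{L:vertical}.

Let $\mathcal Y=\{0,\frac1m,\dots,1\}$. The \emph{generation} $g(y)$ of $y\in\mathcal Y$ is the least $i\geq0$ such that $3^iy$ is an integer. Let $S_0=[0,1]$. For $1\leq i\leq r$, divide $[0,1]$ into $3^{i-1}$ equal intervals, and let $S_i$ be the union of their closed middle thirds. Then $S_i$ has measure $\frac13$, the endpoints of its components are exactly the points of generation $i$, and it contains no point of smaller generation.

The vertices of our cell are $s$, $t$ and the pairs $(y,i)$ with $y\in\mathcal Y$ and $0\leq i\leq r$. We call $y$ the column and $i$ the row. The heights are
\[
h(y,0)=\tfrac12,\qquad h(y,i)=\tfrac12+\eta^i\quad(1\leq i\leq r).
\]
The vertical edges of column $y$ form the path
\[
s,\ (y,0),\ (y,r),\ (y,r-1),\ \dots,\ (y,1),\ t,
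\]
along which $h$ increases. They all carry the current $c\kappa^{g(y)}$, where $c$ makes the total current equal to $1$. A horizontal edge joins $(y,i)$ to $(y+\frac1m,i)$ whenever $[y,y+\frac1m]\subset S_i$. Its weight is $m^{p-1}$ in row $0$ and $\Lambda^pm^{p-1}$ in the other rows.

This is a subgraph of a rectangular grid, with $s$ attached below and $t$ above, so it is indeed a cell. If $u^{[i]}$ is the piecewise linear interpolation of $u$ along row $i$, then
\begin{equation}\label{e:rows}
|u|_H^p=\int_0^1|(u^{[0]})'|^p+\Lambda^p\sum_{i=1}^r\int_{S_i}|(u^{[i]})'|^p.
\end{equation}

For $1\leq i\leq r$, let $\varphi_i$ be the continuous function with $\varphi_i(0)=0$ that has slope $1$ on $S_i$ and $-\frac12$ elsewhere. It vanishes at the points of generation less than $i$, and $|\varphi_i|\leq3^{-i}$. We define three vectors in $F$:
\begin{align*}
x_i^1(y,j)&=\varphi_i(y)\quad\text{if }j=0,\\
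x_i^2(y,j)&=\varphi_i(y)\quad\text{if }j=i,\text{ or if }j>i\text{ and }g(y)=i,
\end{align*}
both being zero at all other vertices, and $x_i^3=-x_i^1-x_i^2$. We also define three functionals:
\[
\ell_i^1(u)=3\int_{S_i}(u^{[i]})',\qquad\ell_i^2(u)=-3\int_{S_i}(u^{[0]})',\qquad\ell_i^3=-\ell_i^1-\ell_i^2.
\]

\begin{lemma}\label{L:three}
The form $\beta$ of any resolution of $F$ satisfies $\sum_{\nu=1}^3\beta(x_i^\nu,\ell_i^\nu)\geq\frac14$ for every $i$.
\end{lemma}

\begin{proof}
If three real numbers add up to zero, then at least two of them have modulus at least half of the largest modulus. Apply this to the numbers $z_j^*(x_i^\nu)$ and to the numbers $\ell_i^\nu(z_j)$, $\nu=1,2,3$. Some index $\nu$ is good for both triples, so
\[
|z_j^*(x_i^2)|\,|\ell_i^1(z_j)|\leq4\sum_{\nu=1}^3|z_j^*(x_i^\nu)|\,|\ell_i^\nu(z_j)|.
\]
Now sum over $j$ and use $\sum_jz_j^*(x_i^2)\ell_i^1(z_j)=\ell_i^1(x_i^2)=1$.
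\end{proof}

The first two pairs will be controlled by the horizontal seminorm, and the third by the vertical one.

\begin{lemma}\label{L:horizontal}
If $J\subset\{1,\dots,r\}$ has $n$ elements, then
\begin{align*}
\E\Big|\sum_{i\in J}\eps_ix_i^1\Big|_H\ \E\Big|\sum_{i\in J}\eps_i\ell_i^1\Big|_H^*&\leq C_p\,\Lambda^{-1}n^{1+\theta},\\
\E\Big|\sum_{i\in J}\eps_ix_i^2\Big|_H\ \E\Big|\sum_{i\in J}\eps_i\ell_i^2\Big|_H^*&\leq C_p\,\Lambda\,n^{1-\theta}.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{e:rows},
\[
\Big|\sum\eps_ix_i^1\Big|_H=\Big\|\sum\eps_i\varphi_i'\Big\|_{L^p(0,1)},\qquad
\Big|\sum\eps_i\ell_i^2\Big|_H^*\leq3\Big\|\sum\eps_i\mathbf 1_{S_i}\Big\|_{L^q(0,1)}.
\]
The summands are bounded by $1$, so by Khintchine's inequality both expectations are at most $C_pn^{1/2}$.

The functionals $\ell_i^1$ live on different rows, whence $|\sum\eps_i\ell_i^1|_H^*\leq3\Lambda^{-1}n^{1/q}$. For $j>i$ the set $S_j$ contains no point of generation $i$. So $x_i^2$ has nonzero horizontal increments only in row $i$, and $|\sum\eps_ix_i^2|_H\leq\Lambda n^{1/p}$. It remains to note that $\frac12+\frac1q=1+\theta$ and $\frac12+\frac1p=1-\theta$.
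\end{proof}

\begin{lemma}\label{L:vertical}
If $\kappa$ is small enough, then $|x_i^3|_V\,|\ell_i^3|_V^*\leq18\,\eta^{1-1/\rho}$ for all $i$.
\end{lemma}

\begin{proof}
There are $n_i=2\cdot3^{i-1}$ columns of generation $i$, each with current $\alpha_i=c\kappa^i$. Let $P$ be the set of vertical edges in these columns that lie between rows $0$ and $i$. Then $\mu(P)=n_i\alpha_i\eta^i$, and
\[
|\ell_i^3(u)|\leq3\sum_{g(y)=i}|u(y,i)-u(y,0)|\leq3\sum_{e\in P}|du(e)|=\frac3{\alpha_i}\int_P|\xi u|\,d\mu.
\]
H\"older's inequality gives
\begin{equation}\label{e:l3}
|\ell_i^3|_V^*\leq3\alpha_i^{-1/\rho}(n_i\eta^i)^{1-1/\rho}.
\end{equation}

We compute $|x_i^3|_V^\rho=\sum_{e\in\mathcal V}a_eb_e^{1-\rho}|dx_i^3(e)|^\rho$ column by column. On columns of generation less than $i$, the function $x_i^3$ vanishes. On a column of generation $i$, it equals $-\varphi_i(y)$ on the consecutive rows $0,r,\dots,i$ and is zero elsewhere. So it jumps across only two edges, by at most $3^{-i}$, and both edges have $b_e\geq\eta^{i-1}/4$. As $\rho\leq2$, these columns contribute at most
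\[
8\,n_i\alpha_i\,3^{-i\rho}\,\eta^{(i-1)(1-\rho)}.
\]
Each remaining column has current at most $\kappa\alpha_i$. Neither $x_i^3$ nor the $b_e$ depend on $\kappa$, so these columns contribute at most $C(r,\eta,p)\kappa\alpha_i$. For small $\kappa$ we may absorb this, for all $i$, by replacing $8$ with $9$. Hence
\[
|x_i^3|_V\leq9\,(n_i\alpha_i)^{1/\rho}\,3^{-i}\,\eta^{-(i-1)(1-1/\rho)}.
\]
Multiplying by \eqref{e:l3} and using $n_i3^{-i}=\frac23$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:graphs}]
Take the cell above, with $\kappa$ as in Lemma \ref{L:vertical}. Suppose that $\chi(Z_N)<D$ for all $N$, and let $\beta_N$ be given by Lemma \ref{L:two}.

We combine \eqref{e:random} for $\beta_N$, \eqref{e:H} and Lemma \ref{L:horizontal}. We may do so with $J=\{1,\dots,r\}$, or with each singleton $J$ and then add up. Recalling that $\Lambda=r^{\theta/2}$, we find
\begin{align*}
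\limsup_N\sum_{i=1}^r\beta_N(x_i^1,\ell_i^1)&\leq C_pD\,r\,\Lambda^{-1}\min\{1,r^\theta\}=C_pD\,r^{1-|\theta|/2},\\
\limsup_N\sum_{i=1}^r\beta_N(x_i^2,\ell_i^2)&\leq C_pD\,r\,\Lambda\min\{1,r^{-\theta}\}=C_pD\,r^{1-|\theta|/2}.
\end{align*}
The same bound holds for the pairs $(x_i^3,\ell_i^3)$, by \eqref{e:V}, Lemma \ref{L:vertical} and \eqref{e:eta}. But Lemma \ref{L:three} says that the three sums add up to at least $r/4$. Therefore $D\geq C_p^{-1}r^{|\theta|/2}$.

By Lemma \ref{L:rep}, it follows that $\sup_N\chi(\dot W^{1,p}(G_N))\geq C_p^{-1}r^{|\theta|/2}$. Since $\theta\neq0$ and $r$ is arbitrary, the theorem is proved.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

We turn a network into a domain by the familiar device of rooms and passages. Let $G$ be a planar network. By F\'ary's theorem it can be drawn with straight edges, of lengths $l_e$. After a rotation there is a unique lowest vertex $v_0$. Write $\mathcal B(v,R)$ for an open disc, and fix $R>0$ so small that the following conditions hold:
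\begin{itemize}
\item the closed discs of radius $R$ about the vertices are disjoint, and each edge meets only the discs at its ends;
\item $4R<l_e$ for all $e$, and every other vertex is at least $R$ higher than $v_0$.
\end{itemize}
For $\tau>0$, let $T_e$ be the open neighbourhood of the edge $e$ of radius $\delta_e=\tau w_el_e^{p-1}$, and set
\[
O=\bigcup_v\mathcal B(v,R)\cup\bigcup_eT_e.
\]
For small $\tau$ we have $\delta_e<R/2$, and $T_e$ meets only the discs at its ends. Two passages then meet only inside the disc at a common end, in a set whose area is at most a constant times $\tau^2$.

\begin{lemma}\label{L:rooms}
For small $\tau$ there are linear maps $A:\dot W^{1,p}(G)\to W^{1,\infty}(O)$ and $B:W^{1,p}(O)\to\dot W^{1,p}(G)$ such that $BA=I$, every $Au$ vanishes on $\mathcal B(v_0,R)$, and
\[
\|\nabla Au\|_{L^p(O)}\leq2\tau^{1/p}\|u\|,\qquad\|Bf\|\leq4\tau^{-1/p}\|\nabla f\|_{L^p(O)}.
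\]
\end{lemma}

\begin{proof}
Normalize $u(v_0)=0$ and let $Au=u(v)$ on $\mathcal B(v,R)$. On the passage along $e=vv'$, let $Au$ depend only on the coordinate $\sigma$ along $e$, measured from $v$. It equals $u(v)$ for $\sigma\leq R$, equals $u(v')$ for $\sigma\geq l_e-R$, and is affine in between. These definitions agree on overlaps, and
\[
\int_O|\nabla Au|^p=\sum_e2\delta_e(l_e-2R)^{1-p}|du(e)|^p\leq2^p\tau\|u\|^p.
\]

Let $Bf(v)$ be the mean of $f$ over $\mathcal B(v,R)$, so that $BA=I$. To compare $Bf(v)$ with $Bf(v')$, shrink the first disc to radius $\delta_e$, translate it along $e$, and expand it again. Integrating along radii and along parallels to $e$ gives
\[
|d(Bf)(e)|\leq\frac1{\delta_e}\int_{T_e}|\nabla f|+\sum_{z\in\{v,v'\}}\int_{\mathcal B(z,R)}\min\Big\{\frac1{\delta_e},\frac1{|x-z|}\Big\}|\nabla f(x)|\,dx.
\]
Choose $\max\{0,\frac1p-\frac1q\}<\alpha<\frac1p$. The minimum above is at most $\delta_e^{-\alpha}|x-z|^{\alpha-1}$, so its norm in $L^q(\mathcal B(z,R))$ is $o(\tau^{-1/p})$ as $\tau\to0$. Let $T_e'$ be the part of $T_e$ outside the other passages. The $L^q$ norm of $\delta_e^{-1}\mathbf 1_{T_e\setminus T_e'}$ is at most a constant times $\tau^{-1+2/q}$, which is also $o(\tau^{-1/p})$. Since $|T_e|\leq3\delta_el_e$ and $\delta_e^{-1}(\delta_el_e)^{1/q}=(\tau w_e)^{-1/p}$, H\"older's inequality yields
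\[
|d(Bf)(e)|\leq3(\tau w_e)^{-1/p}\|\nabla f\|_{L^p(T_e')}+o(\tau^{-1/p})\|\nabla f\|_{L^p(O)},
\]
uniformly in $f$. The sets $T_e'$ are disjoint, and the bound for $B$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Given an integer $n$ and $p\neq2$, use Theorem \ref{T:graphs} to choose a planar network $G$ with $\chi(\dot W^{1,p}(G))>n$. Fix $\tau$, $O$, $A$ and $B$ as in Lemma \ref{L:rooms}.

The same maps serve slightly larger exponents. Keep the norm of $\dot W^{1,p}(G)$ unchanged. There is $\eps>0$ such that, for all $\tilde p\in[p,p+\eps]$,
\[
\|\nabla Au\|_{L^{\tilde p}(O)}\leq3\tau^{1/p}\|u\|,\qquad\|Bf\|\leq5\tau^{-1/p}\|\nabla f\|_{L^{\tilde p}(O)}.
\]
The first bound holds because the range of $A$ is a finite dimensional subspace of $W^{1,\infty}(O)$, and the second by H\"older's inequality. The product of the two constants is $15$, and it does not change when $O$ is dilated. A dilation multiplies the ratio $\|Au\|_{\tilde p}/\|\nabla Au\|_{\tilde p}$ by the dilation factor. So on every sufficiently small copy of $O$, this ratio is at most $1$ for all $u\neq0$ and all these $\tilde p$.

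For fixed $n$, the intervals $[p,p+\eps)$ cover $(1,\infty)\setminus\{2\}$. Any cover of a set of reals by intervals of this shape has a countable subcover. Choose one for each $n$, and list all the corresponding domains as $O_1,O_2,\dots$. Replace $O_j$ by a copy that is sufficiently small in the above sense, has diameter at most $1$, and lies in the strip $(2^{-j},2^{1-j})\times\R$. Place it so that its vertex $v_0$ has height $R/2$, where $R$ is now the rescaled radius. Set
\[
\Omega=\big((0,1)\times(-1,0)\big)\cup\bigcup_jO_j.
\]
The $O_j$ are disjoint. Each of them meets the square, and does so only within its disc $\mathcal B(v_0,R)$. Thus $\Omega$ is a bounded domain, and the functions $Au$, extended by zero, belong to $W^{1,\infty}(\Omega)$.

Now let $\tilde p\neq2$ and let $n$ be arbitrary. One of the $O_j$ comes from a space $Z=\dot W^{1,p}(G)$ with $\chi(Z)>n$ and $\tilde p\in[p,p+\eps)$. Composing $A$ with extension by zero, and $B$ with restriction to $O_j$, we obtain
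\[
Z\prec_{30}W^{1,\tilde p}(\Omega).
\]
By \eqref{e:lust}, the space $W^{1,\tilde p}(\Omega)$ fails local unconditional structure.
\end{proof}

\section{Finitely connected domains}

In this section $\Omega$ is a bounded finitely connected domain. A component of the complement that is a single point is isolated, and filling it in does not change $W^{1,p}(\Omega)$. We may therefore assume that there are no such components.

We first treat the gradient alone. Let $\mathcal G$ be the space of those fields in $L^p(\Omega;\R^2)$ that are gradients of functions in $W^{1,p}_{\mathrm{loc}}(\Omega)$. It is closed, by Poincar\'e's inequality on discs. The next proof combines second order Riesz transforms with the idea behind the pointwise Hardy inequalities of Haj{\l}asz \cite{Haj} and of Kinnunen and Martio \cite{KM}.

\begin{lemma}\label{L:grad}
$\mathcal G$ is complemented in $L^p(\Omega;\R^2)$.
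\end{lemma}

\begin{proof}
Constants in this proof may depend on $\Omega$ and $p$. Let $\mathcal G_0$ be the closure of $\nabla C_c^\infty(\Omega)$ in $L^q(\Omega;\R^2)$. We construct a projection onto $\mathcal G_0$.

Take Whitney squares $Q$ for $\Omega$, of side $l_Q$, and the usual smooth partition of unity $(\phi_Q)$, with bounded overlap and $|\nabla\phi_Q|\leq C/l_Q$. Let $y_Q\notin\Omega$ be a point nearest to $Q$. The $l_Q$ are bounded above, and the diameters of the components of $\R^2\setminus\Omega$ are bounded below. Hence there is $c>0$ such that every circle about $y_Q$ of radius $\sigma\in[cl_Q,2cl_Q]$ contains a point $y_Q(\sigma)\notin\Omega$. Taking the point of least argument makes this choice measurable.

For $f\in C^\infty(\R^2)$, let $m_Q(f)$ be the average of $f(y_Q(\sigma))$ over these $\sigma$. Let $x\in\operatorname{supp}\phi_Q$, and let $\mathcal B$ be a disc about $x$ of radius $Cl_Q$ that contains all the circles. The oscillation of $f$ on a circle is at most the integral of $|\nabla f|$ over it. Averaging in $\sigma$, we obtain
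\[
|f(x)-m_Q(f)|\leq\frac C{l_Q}\int_{\mathcal B}|\nabla f|+\frac C{l_Q^2}\int_{\mathcal B}|f-f(x)|\leq Cl_Q\,\mathcal M(\nabla f)(x),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Put
\[
Tf=\sum_Q\phi_Q\,\big(f-m_Q(f)\big).
\]
The sum is locally finite in $\Omega$. Its finite partial sums belong to $C_c^\infty(\Omega)$, and their gradients are dominated by $C\mathcal M(\nabla f)$. So if $\nabla f\in L^q(\R^2;\R^2)$, then $\nabla Tf\in\mathcal G_0$ and $\|\nabla Tf\|_q\leq C\|\nabla f\|_q$.

For $\Phi\in C_c^\infty(\Omega;\R^2)$, let $f=\Delta^{-1}\dv\Phi$ be the Newtonian potential on $\R^2$. The map $\Phi\mapsto\nabla f$ is a matrix of second order Riesz transforms, and so it is bounded on $L^q$. Thus $P\Phi=\nabla Tf$ extends to a bounded operator from $L^q(\Omega;\R^2)$ to $\mathcal G_0$. If $\Phi=\nabla\psi$ with $\psi\in C_c^\infty(\Omega)$, then $f=\psi$ and all $m_Q(f)$ vanish. So $P$ is a projection onto $\mathcal G_0$.

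It follows that $I-P^*$ projects $L^p(\Omega;\R^2)$ onto the fields with zero divergence in $\Omega$. Rotating vectors by a right angle, we see that the fields with zero curl are complemented as well. Such a field is locally a gradient, and it lies in $\mathcal G$ when its periods around the finitely many holes vanish. Hence $\mathcal G$ is closed and of finite codimension in a complemented subspace, which proves the lemma.
\end{proof}

Poincar\'e's inequality may fail on $\Omega$, so Lemma \ref{L:grad} does not yet control the term $\|f\|_p$. For this we use planarity a second time, through the following theorem.

\begin{theorem}[Lee and Naor \cite{LN}]\label{T:LN}
There is an absolute constant $C_0$ with the following property. Equip the vertices of a finite connected planar graph with positive edge lengths with the shortest path metric. Then every $L$-Lipschitz map from a set of vertices into a Banach space extends to a $C_0L$-Lipschitz map on all vertices.
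\end{theorem}

Below, $\R^m$ carries the $\ell_p$ norm. For $U:\Omega\to\R^m$ we write $|\nabla U|^p=\sum_j|\nabla U_j|^p$.

\begin{lemma}\label{L:approx}
Let $S\subset\R^m$ be a subspace, and let $U\in W^{1,p}_{\mathrm{loc}}(\Omega;\R^m)$ with $|\nabla U|$ and $\dist(U,S)$ in $L^p(\Omega)$. Then
\[
\inf_W\|U-W\|_{W^{1,p}(\Omega;\R^m)}\leq C\big(\|\dist(U,S)\|_p+\|\nabla U\|_p\big),
\]
where $W$ runs over the locally Lipschitz maps from $\Omega$ to $S$, and $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Mollifying along a partition of unity, we can make $U$ smooth by adding a function of arbitrarily small norm in $W^{1,p}(\Omega;\R^m)$. So assume that $U$ is smooth. Fix $\eps>0$ and set
\[
\gamma=|\nabla U|+\eps,\qquad\delta=\dist(U,S)+\eps.
\]
Let $\mathsf d(x,y)$ be the infimum of the integrals of $\gamma$ over polygonal paths in $\Omega$ from $x$ to $y$. Both $U$ and $\delta$ are $1$-Lipschitz for the metric $\mathsf d$.

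Let $\mathcal N\subset\Omega$ be a maximal set whose distinct points satisfy $\mathsf d(x,y)\geq\frac14(\delta(x)+\delta(y))$. For $x\in\mathcal N$, let $W(x)$ be the point of $S$ nearest to $U(x)$. Then $W$ is $5$-Lipschitz on $\mathcal N$.

We extend $W$ to $\Omega$. Let $E\subset\Omega$ be a finite set that contains a fixed point of $\mathcal N$. Join every pair $x,y\in E$ by a polygonal path of $\gamma$-length at most $2\mathsf d(x,y)$. The union of these paths is a finite plane graph, and its metric lies between $\mathsf d$ and $2\mathsf d$ on $E$. Theorem \ref{T:LN} provides a map $E\to S$ that agrees with $W$ on $E\cap\mathcal N$ and is $10C_0$-Lipschitz for $\mathsf d$. Since $S$ is finite dimensional, Tychonoff's theorem lets us pass to a limit in $E$. We get a $10C_0$-Lipschitz extension $W:(\Omega,\mathsf d)\to S$. It is locally Lipschitz in the Euclidean sense, and $|\nabla W|\leq20C_0\gamma$ almost everywhere.

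By maximality, for each $x\in\Omega$ there is $y\in\mathcal N$ with
\[
\mathsf d(x,y)\leq\tfrac14\big(\delta(x)+\delta(y)\big)\leq\tfrac14\big(2\delta(x)+\mathsf d(x,y)\big).
\]
Thus $\mathsf d(x,y)\leq\delta(x)$ and $\delta(y)\leq2\delta(x)$, so that
\[
|U(x)-W(x)|\leq\delta(y)+(1+10C_0)\mathsf d(x,y)\leq(3+10C_0)\delta(x).
\]
Integrate the two pointwise bounds and let $\eps\to0$, recalling that $\Omega$ is bounded.
\end{proof}

Because the constant does not depend on $m$, the usual trace duality converts this nonlinear approximation into a linear projection.

\begin{proof}[Proof of Theorems \ref{T:proj} and \ref{T:finite}]
Let $X=L^p(\Omega)\oplus_p\mathcal G$, and let $Y\subset X$ consist of the pairs $(f,\nabla f)$ with $f\in W^{1,p}(\Omega)$. By Lemma \ref{L:grad}, it suffices for Theorem \ref{T:proj} to show that $Y$ is complemented in $X$.

Suppose that a tensor $\omega\in Y\otimes Y^*$ is written as $\sum_{j=1}^mx_j\otimes y_j^*$ with $x_j\in X$ and $y_j^*\in Y^*$. We claim that
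\begin{equation}\label{e:trace}
|\tr\omega|\leq C\sum_j\|x_j\|\|y_j^*\|.
\end{equation}
Discarding zero terms and rescaling, we may assume that $\|x_j\|^p=\|y_j^*\|^q=\|x_j\|\|y_j^*\|$. Write $x_j=(f_j,\nabla U_j)$, and let $f=(f_j)$ and $U=(U_j)$. Define $S\subset\R^m$ through its orthogonal complement,
\[
S^\perp=\{(y_j^*(y))_j:y\in Y\}.
\]
Viewed as an operator, $\omega$ maps $Y$ into $Y$. So $\sum_j\zeta_jx_j\in Y$ for every $\zeta\in S^\perp$, which means that $\zeta\cdot(f-U)$ is constant on $\Omega$. This constant is linear in $\zeta$. After adding a constant vector to $U$, we may therefore assume that $f-U\in S$ almost everywhere. In particular $\dist(U,S)\leq|f|$.

Lemma \ref{L:approx} gives $W:\Omega\to S$ such that the pairs $y_j=(U_j-W_j,\nabla U_j-\nabla W_j)$ belong to $Y$ and satisfy $\sum_j\|y_j\|^p\leq C^p\sum_j\|x_j\|^p$. The function $f-U+W$ and the partial derivatives of $W$ take values in $S$. Hence $\sum_j\zeta_j(x_j-y_j)=0$ for all $\zeta\in S^\perp$, that is, $\omega=\sum_jy_j\otimes y_j^*$. Now $\tr\omega=\sum_jy_j^*(y_j)$, and H\"older's inequality proves \eqref{e:trace}.

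By \eqref{e:trace} and the Hahn--Banach theorem, the trace extends to a functional on $X\otimes Y^*$ that is bounded for the projective norm. Such a functional is a bounded operator $X\to Y^{**}=Y$, and this operator is the identity on $Y$. This proves Theorem \ref{T:proj}.

So $W^{1,p}(\Omega)$ is isomorphic to a complemented subspace of $L^p(0,1)$. Conversely, if $Q$ is a square with closure in $\Omega$, then
\[
L^p(0,1)\prec_CW^{1,p}(0,1)\prec_CW^{1,p}(Q)\prec_CW^{1,p}(\Omega)
\]
for some $C$. The three relations come from integration and differentiation, from adding and averaging out a variable, and from extension and restriction. Pe{\l}czy\'nski's decomposition method \cite{Pel} states that two spaces, each isomorphic to a complemented subspace of the other, are isomorphic if one of them is isomorphic to its own countable $\ell_p$ sum. This applies to $L^p(0,1)$, and Theorem \ref{T:finite} follows.
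\end{proof}

\section{Sharpness}

The exponent $p=2$ has to be excluded from Theorem \ref{T:main}, since $W^{1,2}(\Omega)$ is a Hilbert space. The dimension cannot be lowered, since $W^{1,p}$ of an interval is isomorphic to $L^p$. By Theorem \ref{T:finite}, every bounded planar example has infinitely many holes.

For $p\neq2$, the isomorphism constant in Theorem \ref{T:finite} cannot be independent of the domain. Indeed, the square with a single $O_j$ attached is finitely connected, and the relation $Z\prec_{30}W^{1,p}$ holds for it as well. Finally, Theorem \ref{T:graphs} shows that for $p\neq2$ no choice of projections onto discrete gradients is bounded in the weighted $\ell_p$ norm uniformly over planar networks.

\begin{thebibliography}{99}

\bibitem{Bor} A. Borzyszkowski, Unconditional decompositions and local unconditional structures in some subspaces of $L_p$, $1\leq p<2$, Studia Math. 76 (1983) 267--278.

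\bibitem{Bou} J. Bourgain, Walsh subspaces of $L^p$-product spaces, S\'eminaire d'Analyse Fonctionnelle 1979--1980, \'Ecole Polytechnique, Palaiseau.

\bibitem{Bur} D. L. Burkholder, Martingale transforms, Ann. Math. Statist. 37 (1966) 1494--1504.

\bibitem{CF} Z. Ciesielski, T. Figiel, Spline bases in classical function spaces on compact $C^\infty$ manifolds I, II, Studia Math. 76 (1983) 1--58, 95--136.

\bibitem{DKO} S. J. Dilworth, D. Kutzarova, M. I. Ostrovskii, Lipschitz-free spaces on finite metric spaces, Canad. J. Math. 72 (2020) 774--804.

\bibitem{FK} C. Fefferman, B. Klartag, Linear extension operators for Sobolev spaces on radially symmetric binary trees, Adv. Nonlinear Stud. 23 (2023).

\bibitem{FJT} T. Figiel, W. B. Johnson, L. Tzafriri, On Banach lattices and spaces having local unconditional structure, with applications to Lorentz function spaces, J. Approx. Theory 13 (1975) 395--412.

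\bibitem{FJN} S. Fu\v{c}\'{\i}k, O. John, J. Ne\v{c}as, On the existence of Schauder bases in Sobolev spaces, Comment. Math. Univ. Carolin. 13 (1972) 163--175.

\bibitem{GL} Y. Gordon, D. R. Lewis, Absolutely summing operators and local unconditional structures, Acta Math. 133 (1974) 27--48.

\bibitem{Haj} P. Haj{\l}asz, Pointwise Hardy inequalities, Proc. Amer. Math. Soc. 127 (1999) 417--423.

\bibitem{JL} F. Jiang, G. K. Luli, Bounded linear Sobolev extension operators on weighted trees via martingales and complemented subspaces of $\ell_p$, arXiv:2612.23729.

\bibitem{JLS} W. B. Johnson, J. Lindenstrauss, G. Schechtman, On the relation between several notions of unconditional structure, Israel J. Math. 37 (1980) 120--129.

\bibitem{Jon} P. W. Jones, Quasiconformal mappings and extendability of functions in Sobolev spaces, Acta Math. 147 (1981) 71--88.

\bibitem{Ket} T. Ketonen, On unconditionality in $L_p$ spaces, Ann. Acad. Sci. Fenn. Ser. A I Math. Dissertationes 35 (1981).

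\bibitem{KM} J. Kinnunen, O. Martio, Hardy's inequalities for Sobolev functions, Math. Res. Lett. 4 (1997) 489--500.

\bibitem{Kis} S. V. Kislyakov, Sobolev imbedding operators and the nonisomorphism of certain Banach spaces, Funct. Anal. Appl. 9 (1975) 290--294.

\bibitem{KTJ} R. A. Komorowski, N. Tomczak-Jaegermann, Banach spaces without local unconditional structure, Israel J. Math. 89 (1995) 205--226.

\bibitem{LN} J. R. Lee, A. Naor, Extending Lipschitz functions via random metric partitions, Invent. Math. 160 (2005) 59--95.

\bibitem{LR} J. R. Lee, P. Raghavendra, Coarse differentiation and multi-flows in planar graphs, Discrete Comput. Geom. 43 (2010) 346--362.

\bibitem{Pel} A. Pe{\l}czy\'nski, Projections in certain Banach spaces, Studia Math. 19 (1960) 209--228.

\bibitem{PW1} A. Pe{\l}czy\'nski, M. Wojciechowski, Sobolev spaces in several variables in $L^1$-type norms are not isomorphic to Banach lattices, Ark. Mat. 40 (2002) 363--382.

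\bibitem{PW2} A. Pe{\l}czy\'nski, M. Wojciechowski, Sobolev spaces, in: Handbook of the Geometry of Banach Spaces, Vol. 2, North-Holland, 2003, 1361--1423.

\bibitem{RW} M. Roginskaya, M. Wojciechowski, Bounded approximation property for Sobolev spaces on simply-connected planar domains, arXiv:1401.7131.

\bibitem{Ros} H. P. Rosenthal, On the subspaces of $L^p$ ($p>2$) spanned by sequences of independent random variables, Israel J. Math. 8 (1970) 273--303.

\bibitem{Ste} E. M. Stein, Topics in Harmonic Analysis Related to the Littlewood--Paley Theory, Princeton University Press, 1970.

\bibitem{Tri} H. Triebel, Function Spaces and Wavelets on Domains, European Mathematical Society, 2008.

\bibitem{YYZ} D. Yang, W. Yuan, Y. Zhao, Planar Sobolev extension and trace, arXiv:2612.16956.

\end{thebibliography}

\end{document}
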